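\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\1{\mathbf{1}}
\def\cG{\mathcal{G}}

\title[Finitary factors over nonamenable groups]{Finitary factor maps between Bernoulli shifts over nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Bernoulli shifts over a countable nonamenable group $G$. Bowen proved that any nontrivial such shift factors onto any other, regardless of their entropies. We show that the factor map can always be chosen to be finitary. More generally, we construct a single finitary code that maps every invariant Gibbs measure of a given finite range onto its product with a Bernoulli shift of infinite entropy. We also show that any two nontrivial full shifts over $G$ are topological factors of each other. One tool is a Marker Lemma with overlaps, modeled on that of McGoff and Pavlov and applied to sets of nearly optimal isoperimetric ratio.
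\end{abstract}

\maketitle

\section{Introduction}

This paper takes up a question that goes back to Keane and Smorodinsky \cite{KS1,KS2}: when can one family of independent random symbols be converted into another by a translation-invariant rule that reads only finitely many input symbols for each output symbol? Throughout, $G$ is a countable group. A \emph{Bernoulli shift} is the shift action of $G$ on $(A^G,p^G)$, where $p$ is a probability vector on a finite or countable set $A$, and it is \emph{nontrivial} if $p$ is not a point mass. A factor map is \emph{finitary} if it becomes continuous after a null set is removed.

For amenable groups the question is governed by entropy, which cannot increase under a factor map \cite{OW}. When $G=\mathbb{Z}$ and the alphabets are finite, a finitary map exists whenever the entropy does not increase \cite{KS1,KS2}. If the entropy drops, one map can even serve many sources at once \cite{HHPR}. Meyerovitch and Spinka \cite{MS} constructed entropy-efficient finitary codings over general amenable groups. Seward \cite{Sew2} proved that Bernoulli shifts with finite alphabets and equal base entropy are finitarily isomorphic over every countably infinite group.

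For nonamenable groups the entropy can go up. Ornstein and Weiss \cite{OW} found a sliding block code over the free group of rank two that turns one fair coin per site into two. Ball \cite{Ball} showed that over any finitely generated nonamenable group, some Bernoulli shift with finite alphabet factors onto all the others. The linear cellular automata of Bartholdi \cite{Bar2} yield, by duality, sliding block codes that increase the base entropy over any nonamenable group. In both results the source must have a large alphabet, depending on the group. Sources of small entropy were treated by Bowen, first for groups with a nonabelian free subgroup \cite{Bow1} and then for all nonamenable groups \cite{Bow2}. The latter proof passes through a measurable substitute for a free subgroup, built from infinite random clusters, and it gives no continuity for the factor map. (The word `finitary' in the title of \cite{Bow2} refers to random walks of finite length.)

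To our knowledge, it has remained open whether Bowen's theorem holds in the finitary category. The essential case is that of a source of small entropy over a group with no free subgroups, such as a free Burnside group of large odd exponent. Our first result answers the question for all nonamenable groups.

\begin{thm}\label{Thm:Bernoulli}
Let $G$ be a countable nonamenable group. Then every nontrivial Bernoulli shift over $G$ admits a finitary factor map onto every Bernoulli shift over $G$.
\end{thm}

One cannot ask for a sliding block code here. If such a code is applied to coins of bias $p$, then each output symbol has probability $q(p)$ for some polynomial $q$ with integer coefficients, and $q(p)\neq 1/2$ when $p$ is transcendental. The proof of Theorem~\ref{Thm:Bernoulli} is elementary and does not use Bowen's theorem. It gives no estimate for the size of the coding window.

The source need not be independent, and the code need not depend on its parameters. In the next statement, $\cG(A,K)$ is the set of shift-invariant Gibbs measures on $A^G$ for interactions of range $K$ (see Section~\ref{Sect:Gibbs}). For suitable $K$, it contains all fully supported Bernoulli measures and all invariant Ising or Potts states on a given Cayley graph, at all positive temperatures. We write $\lambda$ for the fair product measure on $\Omega=\{0,1\}^{\N}$.

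\begin{thm}\label{Thm:Gibbs}
Let $G$ be a countable nonamenable group, $A$ a finite set with $|A|\ge2$, $K\subset G$ a nonempty finite set, and $\gamma>0$. There exist an invariant Borel set $X_*\subset A^G$ and continuous equivariant maps $\psi:X_*\to A^G$ and $\varphi:X_*\to\Omega^G$ such that every $\mu\in\cG(A,K)$ satisfies
\[
\mu(X_*)=1,\qquad (\psi,\varphi)_*\mu=\mu\times\lambda^G,\qquad \mu\{x:\psi(x)_e\ne x_e\}<\gamma .
\]
\end{thm}

Part of the construction also gives a topological counterpart of Theorem~\ref{Thm:Bernoulli}.

\begin{thm}\label{Thm:Top}
Let $G$ be a countable nonamenable group, and let $A$ and $A'$ be nonempty finite sets with $|A|\ge2$. Then there is a surjective sliding block code $A^G\to (A')^G$.
\end{thm}

Our Marker Lemma is modeled on the one that McGoff and Pavlov \cite{MP} used to show that the entropies of the subshift factors of a subshift are dense. They generalize Krieger's Marker Lemma \cite{Kr} by letting the markers overlap, and they erase symbols on sparse sets, so that each erasure removes little entropy. Their lemma holds in every countable group, although they apply it only to amenable ones. We also use markers and an erasure, but on a nonamenable group, where a sparse erasure turns out to release an unlimited amount of randomness.

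The erasure exposes a sparse family of fair bits, by von Neumann's device of comparing $01$ with $10$ \cite{vN}. The markers place almost disjoint translates of a finite set $B$ at density comparable to $1/|B|$. The main new point is to choose $B$ so that $|SB|/|B|$ is close to its infimum, for a suitable large set $S$. Then the much larger translates of $SB$ are forced to be almost disjoint as well, in every finite subfamily. Each of them can therefore produce its own long list of parity checks of the exposed bits, and all of these checks are independent. This use of local codes on an expanding structure is in the spirit of expander codes \cite{SS} and of \cite{Bar2}.

Section~\ref{Sect:Background} fixes notation and collects standard facts. Sections~\ref{Sect:Marker}--\ref{Sect:Erase} develop the markers and the erasure, and the three theorems are proved in Sections~\ref{Sect:Pf1}, \ref{Sect:Pf2}, and \ref{Sect:Pf3}.

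\section{Background and notation}\label{Sect:Background}

\subsection{Nonamenable groups}

We write $e$ for the identity of $G$. By F{\o}lner's criterion, if $G$ is nonamenable, then there are a finite set $S_0$ and $c>0$ such that $|S_0D|\ge(1+c)|D|$ for all finite $D\subset G$. Taking powers of $S_0$ gives the following.

\begin{lemma}\label{Lemma:Folner}
If $G$ is nonamenable and $\kappa>1$, then there is a finite set $S\subset G$ such that $|SD|\ge\kappa|D|$ for all finite $D\subset G$.
\end{lemma}

A nonamenable group is not locally finite, so it has an infinite finitely generated subgroup. Also, for finite subsets $P,Q$ of an infinite group, one can inductively choose $g_0=e,g_1,g_2,\dots$ so that the sets $Qg_iP$ are pairwise disjoint.

\subsection{Symbolic dynamics}

Alphabets carry the discrete topology, and products carry the product topology. The shift on $A^G$ is given by $(\sigma^gx)_h=x_{hg}$. We write $x(D)$ for the restriction of $x$ to $D\subset G$, and $[w]$ for the cylinder set of a pattern $w$. A \emph{sliding block code} is a continuous equivariant map between full shifts with finite alphabets. A \emph{factor map} between invariant measures is an equivariant measurable map taking one measure to the other. It is \emph{finitary} if its restriction to some invariant set of full measure is continuous. Compositions of finitary factor maps are finitary.

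For $F\subset A^G$ and $x\in A^G$, let
\[
M_F(x)=\{g\in G:\sigma^gx\in F\}.
\]
Then $M_F(\sigma^hx)=M_F(x)h^{-1}$.

\begin{defn}
An element $s\in G\setminus\{e\}$ is a \emph{period} of a pattern $w\in A^T$ if $w_t=w_{ts}$ whenever $t$ and $ts$ both lie in $T$.
\end{defn}

\subsection{Gibbs measures}\label{Sect:Gibbs}

Let $G$ be infinite, and let $A$ and $K\subset G$ be finite and nonempty. An \emph{interaction of range $K$} is a function $f:A^G\to\R$ that depends only on $x(K)$. A probability measure $\mu$ is \emph{Gibbs} for $f$ if, for each finite $D\subset G$, the conditional probability of $x(D)$ given $x(G\setminus D)$ is almost surely proportional to
\begin{equation}\label{Eqn:Gibbs}
\exp\Bigl(\sum_{g\in K^{-1}D}f(\sigma^gx)\Bigr).
\end{equation}
Let $\cG(A,K)$ be the set of invariant probability measures that are Gibbs for some interaction of range $K$. For $j\ge1$, let $\cG_j$ consist of those $\mu\in\cG(A,K)$ for which each value of $x_e$ has conditional probability at least $1/j$ given $x(G\setminus\{e\})$, almost surely. Each $\mu\in\cG(A,K)$ lies in $\cG_j$ for all large $j$. By successive conditioning, if $\mu\in\cG_j$, $D$ is finite, and $w\in A^D$, then
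\begin{equation}\label{Eqn:Energy}
\mu\bigl([w]\mid x(G\setminus D)\bigr)\ge j^{-|D|}\quad\text{almost surely.}
\end{equation}

\begin{lemma}\label{Lemma:Condition}
If $\mu\in\cG(A,K)$ and $E$ is an invariant Borel set with $\mu(E)>0$, then $\mu(\,\cdot\mid E)\in\cG(A,K)$.
\end{lemma}
\begin{proof}
Let $D$ be finite. Approximate $E$ in measure by a clopen set. Some translate of this set depends only on coordinates outside $D$, and it approximates $E$ equally well. Hence $E$ agrees up to a null set with an event determined by $x(G\setminus D)$. Conditioning on $E$ therefore does not change the conditional probabilities \eqref{Eqn:Gibbs}, and it preserves invariance.
\end{proof}

\subsection{Other preliminaries}

The \emph{weight} of a vector over $\F_2$ is its number of nonzero entries. We need a weak form of the Gilbert--Varshamov bound.

\begin{lemma}\label{Lemma:GV}
For each $n\ge1$, there is a subspace of $\F_2^n$ of dimension at least $n/2$ in which every nonzero vector has weight greater than $n/10$.
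\end{lemma}
\begin{proof}
Let $L$ be a maximal subspace with the weight property. Every vector lies within Hamming distance $n/10$ of $L$, since otherwise it could be adjoined to $L$. Thus
\[
2^n\le|L|\sum_{k\le n/10}\binom nk\le|L|\,2^{H(1/10)n},
\]
where $H$ is the binary entropy function in base $2$. Finally, $H(1/10)<1/2$.
\end{proof}

\section{Marker Lemma}\label{Sect:Marker}

The following lemma has the same form as \cite[Section 3]{MP}: markers with controlled overlap can be placed everywhere except where the configuration is locally periodic. It is proved by the same induction over patterns. The difference is that we limit the proportion of each block that is overlapped, as in the $\epsilon$-disjoint families of Ornstein and Weiss \cite{OW}, and we gain a lower bound on how much is covered. For free actions of amenable groups, clopen families of this kind appear in \cite{DH}.

\begin{lemma}\label{Lemma:Marker}
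Let $G$ be a countable group and $A$ a finite alphabet. Let $B,T\subset G$ be finite and nonempty, let $U\subset A^G$ be clopen, and let $\epsilon\in(0,1)$. Then there is a clopen set $F\subset U$ such that
\begin{enumerate}
\item for all $x\in A^G$ and all finite $C\subset M_F(x)$, we have $|BC|\ge(1-\epsilon)|B||C|$, and
\item if $x\in U$ and $x(T)$ has no period in $B^{-1}B$, then $|B\cap BM_F(x)|\ge\epsilon|B|$.
\end{enumerate}
\end{lemma}
\begin{proof}
List the patterns in $A^T$ with no period in $B^{-1}B$ as $w_1,\dots,w_r$. Put $F_0=\varnothing$ and
\[
F_i=F_{i-1}\cup\bigl\{x\in U\cap[w_i]:|B\cap BM_{F_{i-1}}(x)|<\epsilon|B|\bigr\}.
\]
The inequality involves only $M_{F_{i-1}}(x)\cap B^{-1}B$, so each $F_i$ is clopen. Let $F=F_r$.

To prove (1), define the \emph{rank} of $c\in M_F(x)$ to be the index $i$ with $\sigma^cx\in[w_i]$. Suppose that distinct elements $c,c'$ have the same rank $i$ and that $Bc\cap Bc'\ne\varnothing$. Then $s=c'c^{-1}$ lies in $B^{-1}B\setminus\{e\}$. Whenever $t,ts\in T$, we have
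\[
w_i(ts)=x_{tsc}=x_{tc'}=w_i(t).
\]
Thus $s$ is a period of $w_i$, a contradiction. So blocks $Bc$ of equal rank are disjoint. Moreover, if $c$ has rank $i$, then $\sigma^cx\in F_i\setminus F_{i-1}$, and hence
\[
|Bc\cap BM_{F_{i-1}}(x)|=|B\cap BM_{F_{i-1}}(\sigma^cx)|<\epsilon|B|.
\]
If $C$ is listed in order of rank, then each block $Bc$ therefore has more than $(1-\epsilon)|B|$ elements outside the preceding blocks. This gives (1).

For (2), let $x\in U\cap[w_i]$. If $x\in F_i$, then $e\in M_F(x)$ and so $B\subset BM_F(x)$. Otherwise $|B\cap BM_{F_{i-1}}(x)|\ge\epsilon|B|$ by the definition of $F_i$.
\end{proof}

\section{Density and expansion}\label{Sect:Density}

We now draw one consequence from each part of the Marker Lemma. The first is that the markers have density of order $1/|B|$. For disjoint blocks, maximality would only guarantee $1/|B^{-1}B|$, which is not enough for our purposes.

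\begin{lemma}\label{Lemma:Density}
In the setting of Lemma~\ref{Lemma:Marker}, let $\Pi$ be the set of $x$ for which $x(T)$ has a period in $B^{-1}B$. Then every invariant probability measure $\nu$ satisfies
\[
\nu(F)\ge\frac{\epsilon}{|B|}\bigl(\nu(U)-\nu(\Pi)\bigr).
\]
\end{lemma}
\begin{proof}
The quantity $|B\cap BM_F(x)|$ is at most the number of pairs $(b,b')\in B^2$ with $b^{-1}b'\in M_F(x)$. Its integral is therefore at most $|B|^2\nu(F)$. By Lemma~\ref{Lemma:Marker}(2), the integral is at least $\epsilon|B|\,\nu(U\setminus\Pi)$.
\end{proof}

The second consequence is where nonamenability is used.

\begin{lemma}\label{Lemma:Expand}
Let $G$ be nonamenable, $\epsilon\in(0,1)$, and $\kappa>1$. There are nonempty finite sets $B,W\subset G$ with $|W|\ge\kappa|B|$ and the following property. Every nonempty finite $C\subset G$ with $|BC|\ge(1-\epsilon)|B||C|$ contains an element $c$ such that
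\[
|Wc\cap W(C\setminus\{c\})|\le4\epsilon|W|.
\]
\end{lemma}
\begin{proof}
Take $S$ from Lemma~\ref{Lemma:Folner}, and let
\[
\rho=\inf\bigl\{|SD|/|D|:D\subset G\text{ finite and nonempty}\bigr\}\ge\kappa .
\]
Choose $B$ with $|SB|\le(1+\epsilon)\rho|B|$, and put $W=SB$. Then $|W|\ge\kappa|B|$. For $C$ as in the statement, the definition of $\rho$ applied to $D=BC$ gives
\[
|WC|\ge\rho|BC|\ge\frac{1-\epsilon}{1+\epsilon}|W||C|\ge(1-2\epsilon)|W||C|.
\]
Let $n_1$ be the number of points lying in $Wc$ for exactly one $c\in C$. Counting with multiplicity gives $|W||C|\ge n_1+2(|WC|-n_1)$, so
\[
n_1\ge2|WC|-|W||C|\ge(1-4\epsilon)|W||C|.
\]
Hence some $Wc$ contains at least $(1-4\epsilon)|W|$ of these points.
\end{proof}

\section{Erasing a sparse set of symbols}\label{Sect:Erase}

Fix a nonamenable group $G$, a finite alphabet $A\supset\{0,1\}$, and a nonempty finite set $K\subset G$. Choose a finite symmetric set $R\subset G\setminus\{e\}$ that generates an infinite subgroup and satisfies $|R|\ge3$ and $KK^{-1}\subset R\cup\{e\}$. Let $\ell$ be the word length on $\langle R\rangle$. Fix $a\in R$ and $u\in\langle R\rangle$ with $\ell(u)=7$, and put
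\[
I=\{e,a\},\qquad V=(RI\setminus I)\cup\{u\},\qquad Q=\{h\in\langle R\rangle:\ell(h)\le17\}.
\]
Note that $R\setminus\{a\}\subset V$, and that all elements of $V\cup I$ other than $u$ have length at most $2$.

\begin{defn}
An element $c\in G$ is a \emph{frame} of $x\in A^G$ if $x$ equals $1$ on $Vc$ and $0$ on $(Q\setminus(V\cup I))c$. A frame $c$ is a \emph{slot} if $\{x_c,x_{ac}\}=\{0,1\}$. To \emph{flip} the slot $c$ is to exchange the symbols at $c$ and $ac$.
\end{defn}

\begin{lemma}\label{Lemma:Frames}
If $c$ and $c'$ are distinct frames of $x$, then $Ic\cap Qc'=\varnothing$.
\end{lemma}
\begin{proof}
After translating, we may assume that $c'=e$. Suppose that $h\in Ic\cap Q$.

First assume that $\ell(h)\ge10$. Choose $h_1\in Rh$ and $h_2\in Rh_1$ of lengths $\ell(h)-1$ and $\ell(h)-2$. Since $|Ic|=2$, one of them lies outside $Ic$. Let $h'$ be the first that does. Then $h'\in(RI\setminus I)c$, so $x_{h'}=1$. But $8\le\ell(h')\le17$, so the frame at $e$ requires $x_{h'}=0$, a contradiction.

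Now assume that $\ell(h)\le9$. Then $\ell(c)\le10$, so $Vc\subset Q$. As $x$ equals $1$ on $Vc$, we get $Vc\subset V\cup I$. Since $R\setminus\{a\}$ has at least two elements, one of them, say $r$, satisfies $rc\ne u$. Then $\ell(rc)\le2$, and so $\ell(c)\le3$. It follows that $\ell(uc)\ge4$, which forces $uc=u$. Thus $c=e$, again a contradiction.
\end{proof}

By the lemma, any set of slots of $x$ can be flipped simultaneously, and every slot of $x$ is a slot of the resulting point $x'$. Since $x$ is recovered from $x'$ by the same flips, the two points have exactly the same slots.

Let $\zeta:A^G\to A^G$ be the sliding block code that flips every slot $c$ with $x_c=1$. This is our erasure. It forgets the symbols $x_c$ at the slots and nothing else. Thus, for $z\in\zeta(A^G)$, the map $x\mapsto(x_c)_c$ identifies $\zeta^{-1}(z)$ with the set of all $\{0,1\}$-valued functions on the slots of $z$.

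\begin{lemma}\label{Lemma:Fair}
Let $\mu\in\cG(A,K)$. Conditionally on $\zeta(x)$, the symbols $x_c$ at the slots $c$ are independent fair bits.
\end{lemma}
\begin{proof}
Let $\tau_g$ be the involution that flips $g$ if $g$ is a slot, and does nothing otherwise. We claim that $\tau_g$ preserves $\mu$. By invariance, it suffices to treat $g=e$.

Condition on $x(G\setminus I)$, and suppose that $e$ is a frame. For $D=I$, the sum in \eqref{Eqn:Gibbs} depends only on the coordinates in $KK^{-1}I\subset RI\cup I$. In either of the two fillings of the slot, these coordinates all equal $1$ except for a single $0$ at some $h\in I$. Let $\1$ be the constant configuration, and let $\1^k$ differ from it by a single $0$ at $k$. The windows $Kg$ containing $h$ are those with $g=k^{-1}h$ for $k\in K$. So the sum exceeds its value at $\1$ by
\[
\sum_{k\in K}\bigl(f(\1^k)-f(\1)\bigr),
\]
which does not depend on $h$. The two fillings are thus equally likely, proving the claim.

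Since $\zeta\circ\tau_g=\zeta$, almost every conditional measure of $\mu$ on a fiber of $\zeta$ is invariant under all $\tau_g$. The only probability measure on a product of copies of $\{0,1\}$ that is invariant under each coordinate flip is the fair product measure.
\end{proof}

Next we check that the erased configuration is rarely periodic, so that the Marker Lemma can be applied to it.

\begin{lemma}\label{Lemma:Periods}
Let $j\ge1$ and $\eta>0$, and let $P\subset G$ be finite with $e\in P$. There is a nonempty finite set $T\subset G$ such that every $\mu\in\cG_j$ satisfies
\[
\mu\{x:\zeta(x)(T)\text{ has a period in }P\}\le\eta .
\]
\end{lemma}
\begin{proof}
Choose $g_1,\dots,g_n$ with the sets $Qg_iP$ pairwise disjoint, and let $T=\bigcup_ig_iP$. Fix $s\in P\setminus\{e\}$. Let $E_i$ be the event that $x_{g_i}=1$ and that $x$ equals $0$ on the rest of $Qg_i\cup Qg_is$.

If $h\in Ic$ for a slot $c$, then $Vc\subset Qh$, so $x$ has at least two $1$s in $Qh$. Hence on $E_i$ the map $\zeta$ changes neither $x_{g_i}=1$ nor $x_{g_is}=0$, and $s$ is not a period of $\zeta(x)(T)$. By \eqref{Eqn:Energy}, the probability that no $E_i$ occurs is at most $(1-j^{-2|Q|})^n$. It remains to sum over $s$ and take $n$ large.
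\end{proof}

\section{Proof of Theorem \ref{Thm:Bernoulli}}\label{Sect:Pf1}

We keep the notation of Section~\ref{Sect:Erase}. Most of the work is in the following proposition, which will be used for Theorem~\ref{Thm:Gibbs} as well.

\begin{prop}\label{Prop:Main}
There exist an invariant Borel set $X_*\subset A^G$ and a continuous equivariant map $\Phi:X_*\to\Omega^G$ such that every $\mu\in\cG(A,K)$ satisfies $\mu(X_*)=1$ and
\[
(\zeta,\Phi)_*\mu=\zeta_*\mu\times\lambda^G .
\]
\end{prop}
\begin{proof}
We first divide the slots into types. Choose $g_0=e,g_1,g_2,\dots$ with the sets $Qg_i$ pairwise disjoint. For $j\ge1$, let $N_j$ be the set of points for which $e$ and $g_j$ are slots and $g_1,\dots,g_{j-1}$ are not. Call the elements of $M_{N_j}(x)$ the \emph{slots of type $j$}. The sets $N_j$ are clopen and pairwise disjoint, and $\zeta^{-1}(N_j)=N_j$. Since $N_j$ contains a cylinder on $\bigcup_{i\le j}Qg_i$, the bound \eqref{Eqn:Energy} gives
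\begin{equation}\label{Eqn:Delta}
\zeta_*\mu(N_j)\ge\delta_j:=j^{-(j+1)|Q|}\qquad\text{for all }\mu\in\cG_j.
\end{equation}

For each $j$, we make the following choices. Put
\[
\epsilon_j=\delta_j/80,\qquad\kappa_j=32/(\epsilon_j\delta_j^2),
\]
and let $B_j$ and $W_j$ be given by Lemma~\ref{Lemma:Expand} for these parameters. Define the clopen set
\[
U_j=\bigl\{z:|W_j\cap M_{N_j}(z)|\ge\delta_j|W_j|/2\bigr\}.
\]
Let $T_j$ be given by Lemma~\ref{Lemma:Periods} with $P=B_j^{-1}B_j$ and $\eta=\delta_j/4$. Apply the Marker Lemma to $B_j$, $T_j$, $U_j$, and $\epsilon_j$ to obtain a clopen set $F_j\subset U_j$. Finally, let $m_j=\lceil\delta_j|W_j|/4\rceil$.

\begin{claim}\label{Claim:Supply}
If $\mu\in\cG_j$, then $m_j\cdot\zeta_*\mu(F_j)\ge2$.
\end{claim}
\begin{proof}
Let $\nu=\zeta_*\mu$. The function $|W_j\cap M_{N_j}(z)|/|W_j|$ is at most $1$, and it is less than $\delta_j/2$ off $U_j$. Its integral is at least $\delta_j$ by \eqref{Eqn:Delta}. Hence $\nu(U_j)\ge\delta_j/2$. By Lemma~\ref{Lemma:Density} and the choice of $T_j$,
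\[
m_j\nu(F_j)\ge\frac{\delta_j|W_j|}{4}\cdot\frac{\epsilon_j}{|B_j|}\cdot\frac{\delta_j}{4}\ge\frac{\kappa_j\epsilon_j\delta_j^2}{16}=2. \qedhere
\]
\end{proof}

We now attach parity checks to the markers. For each $j$ and each $Y\subset W_j$ with $|Y|\ge\delta_j|W_j|/2$, use Lemma~\ref{Lemma:GV} to fix vectors $v^{j,Y}_1,\dots,v^{j,Y}_{m_j}\in\F_2^Y$ such that every sum of a nonempty subfamily has weight greater than $|Y|/10$. Note that
\begin{equation}\label{Eqn:Weight}
|Y|/10\ge\delta_j|W_j|/20=4\epsilon_j|W_j|.
\end{equation}

Let $x\in A^G$ and $z=\zeta(x)$. A \emph{ticket} is a triple $(c,j,i)$ with $c\in M_{F_j}(z)$ and $1\le i\le m_j$. We call $c$ its \emph{location} and $j$ its \emph{type}. Given a ticket, put $Y=W_j\cap M_{N_j}(\sigma^cz)$. Then $Yc$ is the set of slots of type $j$ in $W_jc$, and $|Y|\ge\delta_j|W_j|/2$ because $F_j\subset U_j$. The \emph{vector} of the ticket is the element of $\F_2^G$ that equals $v^{j,Y}_i(y)$ at $yc$ for $y\in Y$ and vanishes elsewhere. Its \emph{value} is
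\[
\sum_{y\in Y}v^{j,Y}_i(y)\,x_{yc}\in\F_2 .
\]
The tickets and their vectors depend only on $z$.

\begin{claim}\label{Claim:Indep}
For every $z$, the vectors of the tickets are linearly independent.
\end{claim}
\begin{proof}
Consider a nonempty finite set of tickets. Fix a type $j$ that occurs in it, and let $C\subset M_{F_j}(z)$ be the set of locations of its tickets of type $j$. By Lemmas~\ref{Lemma:Marker}(1) and~\ref{Lemma:Expand}, there is $c\in C$ such that at most $4\epsilon_j|W_j|$ points of $W_jc$ lie in $W_j(C\setminus\{c\})$.

By \eqref{Eqn:Weight}, the sum of the vectors of our tickets of type $j$ at $c$ has more than $4\epsilon_j|W_j|$ nonzero entries, all in $W_jc$. So it is nonzero at some $g\notin W_j(C\setminus\{c\})$. The vectors of our other tickets of type $j$ vanish at $g$. So do the vectors of all other types, because $g$ is a slot of type $j$. Thus the total sum is nonzero at $g$.
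\end{proof}

It remains to hand out the tickets, which we do by the usual greedy matching. Partition the set of types into infinite sets $J_1,J_2,\dots$. Fix $n$, and call a ticket an \emph{$n$-ticket} if its type lies in $J_n$. Enumerate the triples $(h,j,i)$ with $h\in G$, $j\in J_n$, and $1\le i\le m_j$ as $(h_k,j_k,i_k)_{k\ge1}$. At step $k$, each site $g\in G$ that does not yet hold an $n$-ticket takes $(h_kg,j_k,i_k)$, provided that this is a ticket and has not been taken before.

No conflicts arise, since $g\mapsto h_kg$ is injective. The procedure is equivariant. By induction on $k$, whether $g$ takes a ticket at step $k$ is determined by finitely many coordinates of $z$.

\begin{claim}\label{Claim:Match}
For each $\mu\in\cG(A,K)$ and each $n$, almost surely every site receives an $n$-ticket.
\end{claim}
\begin{proof}
Let $E$ be the invariant Borel set of points $x$ for which some site $g$ never receives one. For $x\in E$, every $n$-ticket $(c,j,i)$ is eventually taken, since otherwise $g$ would take it at the step corresponding to $(cg^{-1},j,i)$.

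Suppose that $\mu(E)>0$, and let $\mu'=\mu(\,\cdot\mid E)$. By Lemma~\ref{Lemma:Condition}, we have $\mu'\in\cG_j$ for all large $j$, and in particular for some $j\in J_n$. By Claim~\ref{Claim:Supply}, the expected number of $n$-tickets located at $e$ is at least $2$ under $\mu'$. Since all of them are taken, and since $\mu'$ is invariant, this expectation equals
\[
\sum_k\mu'\{h_k^{-1}\text{ takes a ticket at step }k\}
=\sum_k\mu'\{e\text{ takes a ticket at step }k\}.
\]
The last sum is at most $1$, a contradiction.
\end{proof}

Let $X_*$ be the set of $x$ for which every site receives an $n$-ticket for every $n$. This is an invariant Borel set, membership in it depends only on $\zeta(x)$, and $\mu(X_*)=1$ by Claim~\ref{Claim:Match}. For $x\in X_*$, let the $n$th bit of $\Phi(x)_g$ be the value of the $n$-ticket held by $g$. The map $\Phi$ is equivariant. It is continuous on $X_*$, because a ticket is received after finitely many steps and its value involves finitely many coordinates.

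Finally, condition on $\zeta(x)=z$. This determines the allocation of the tickets, and distinct pairs $(g,n)$ receive distinct tickets. By Claim~\ref{Claim:Indep} and Lemma~\ref{Lemma:Fair}, the bits of $\Phi(x)$ are then linearly independent linear functions of independent fair bits. Any $k$ of them form a surjective linear map onto $\F_2^k$, so they are uniformly distributed. Thus the conditional law of $\Phi(x)$ is $\lambda^G$ for almost every $z$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Bernoulli}]
Let $(A^G,p^G)$ be a nontrivial Bernoulli shift, and choose a symbol $b$ with $0<p(b)<1$. Recording the occurrences of $b$ gives a continuous factor map onto a Bernoulli measure in $\cG(\{0,1\},\{e\})$. By Proposition~\ref{Prop:Main}, this measure has $(\Omega^G,\lambda^G)$ as a finitary factor.

Let $p'$ be the probability vector of the target, on the alphabet $A'$. Choose disjoint open subintervals of $[0,1]$ with lengths $p'(b')$ for $b'\in A'$. Reading elements of $\Omega$ as binary expansions, we obtain a continuous map from an open subset of $\Omega$ of full measure to $A'$ that sends $\lambda$ to $p'$. Applying it at every site gives a finitary factor map from $(\Omega^G,\lambda^G)$ onto the target. The composition of the three maps is the required one.
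\end{proof}

\section{Proof of Theorem \ref{Thm:Gibbs}}\label{Sect:Pf2}

The idea is to spend the first output bit at each slot on undoing the erasure.

\begin{proof}[Proof of Theorem \ref{Thm:Gibbs}]
Name two symbols of $A$ as $0$ and $1$. In Section~\ref{Sect:Erase}, choose $R$ with $|R|>2/\gamma$, and take $X_*$ and $\Phi$ from Proposition~\ref{Prop:Main}. For $x\in X_*$, let $\psi(x)$ be the point of $\zeta^{-1}(\zeta(x))$ whose symbol at each slot $c$ is the first bit of $\Phi(x)_c$. Let $\varphi(x)$ be obtained from $\Phi(x)$ by deleting the first bit at every site. Both maps are continuous and equivariant.

Let $\mu\in\cG(A,K)$, and condition on $\zeta(x)=z$. By Proposition~\ref{Prop:Main}, the points $\psi(x)$ and $\varphi(x)$ are then independent, $\varphi(x)$ has law $\lambda^G$, and the symbols of $\psi(x)$ at the slots are independent fair bits. By Lemma~\ref{Lemma:Fair}, the conditional law of $\psi(x)$ is the same as that of $x$. Integrating over $z$ gives $(\psi,\varphi)_*\mu=\mu\times\lambda^G$.

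Since $R^{-1}R\subset Q$, Lemma~\ref{Lemma:Frames} shows that the sets $Rc$ are pairwise disjoint as $c$ ranges over the slots. By invariance, a given site is therefore a slot with probability at most $1/|R|$. If $\psi(x)_e\ne x_e$, then $e$ or $a^{-1}$ is a slot. This has probability at most $2/|R|<\gamma$.
\end{proof}

\section{Proof of Theorem \ref{Thm:Top}}\label{Sect:Pf3}

Here no measure has to be preserved, so we may write a paradoxical decomposition into the input. Paradoxical decompositions are used in a similar way in \cite{Bar1,Sew1}, with alphabets that depend on the group. The frames of Section~\ref{Sect:Erase} allow us to work with two symbols.

\begin{proof}[Proof of Theorem \ref{Thm:Top}]
Use the notation of Section~\ref{Sect:Erase} with $K=\{e\}$. Call a frame $c$ a \emph{center} if $x_c=x_{ac}=1$. Fix $S$ as in Lemma~\ref{Lemma:Folner} with $\kappa=2$, and fix $g_0=e,g_1,g_2,\dots$ with the sets $Qg_i$ pairwise disjoint. For $n\ge1$, put
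\[
W=\bigcup_{i=0}^nQg_i,\qquad E=W^{-1}W,\qquad k=\lceil\log_2|E|\rceil+1 .
\]
Since $|E|\le|Q|^2(n+1)^2$, the size of $ES^k$ is bounded by a polynomial in $n$. Fix $n$ so large that an ordered pair of elements of $ES^k$ can be encoded by $n-1$ bits.

Let $C\subset G$ be maximal such that the sets $Wc$, $c\in C$, are pairwise disjoint. Then $Eg$ meets $C$ for every $g\in G$. Each $c$ lies in $Eg$ for only $|E|$ elements $g$, so for finite $D\subset C$ we have
\[
|C\cap ES^kD|\ge|S^kD|/|E|\ge2|D|.
\]
By Hall's marriage theorem, there is an injection $\alpha:C\times\{0,1\}\to C$ with $\alpha(c,i)\in ES^kc$ for all $(c,i)$.

Consider the configurations built as follows. For each $c\in C$, place a center at $c$ and slots at $g_1c,\dots,g_nc$, and write $0$ at all remaining sites. The first $n-1$ of these slots encode the two \emph{pointers} $\alpha(c,0)c^{-1}$ and $\alpha(c,1)c^{-1}$. The last one holds an arbitrary \emph{data bit}.

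Such a configuration has no frames besides the ones we placed. Indeed, if $g$ is a frame and $r\in R\setminus\{a\}$, then $x_{rg}=1$, so $rg\in(V\cup I)c'$ for some placed frame $c'$. Then $g\in Qc'$, and $g=c'$ by Lemma~\ref{Lemma:Frames}. In particular, the set of centers is exactly $C$.

Now fix an ordering of $E$, an integer $d$, and a surjection $\{0,1\}^{2^d}\to(A')^E$. Define a sliding block code by the following rule at the site $g$.
\begin{enumerate}
\item Find the first $h\in E$ such that $c=hg$ is a center.
\item Starting from $c$, follow $d$ successive pointers in each of the $2^d$ possible ways, and collect the data bits at the endpoints.
\item Convert these bits into a table in $(A')^E$, and output its entry at $h$.
\end{enumerate}
If any step cannot be carried out, output a fixed symbol.

For the configurations built above, every step succeeds. The $d$-fold iterate $C\times\{0,1\}^d\to C$ of $\alpha$ is injective, so the tables at all centers can be prescribed independently by choosing the data bits. Distinct sites $g$ consult distinct pairs $(c,h)$, because $g=h^{-1}c$. Hence every point of $(A')^G$ is an output.
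\end{proof}

The all-zero configuration and a configuration with a single $1$ have no frames, so they have the same image under this code. Taking $A'=A$, we see that Moore's half of the Garden of Eden theorem fails over every nonamenable group for every alphabet with at least two symbols. Bartholdi \cite{Bar1} proved this for an alphabet depending on the group.

\end{document}
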